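\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A converse of the Choi-Effros theorem for locally split extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L05, 46L06, 46L07, 20F65}
\keywords{completely positive lifting, locally split extension, exactness, nuclearity, operator system}

\begin{abstract}
We prove that a separable exact $C^*$-algebra $\mathcal A$ is nuclear if and only if every locally split extension
$$0 \to \mathcal I \to \mathcal B \to \mathcal A \to 0$$
is semisplit. Thus the local liftings in the Effros-Haagerup theorem cannot always be made global for any non-nuclear exact $C^*$-algebra.

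As a consequence, every separable non-nuclear $C^*$-algebra with the completely contractive approximation property, for instance $C^*_r(\mathbb F_2)$, has an extension with a completely contractive section but no completely positive section. The proof rests on a sequence of quotients of a free group which look free to matrix norms, although a large family of free subgroups becomes finite in them.
\end{abstract}

\maketitle

\section{Introduction}

By the Choi-Effros theorem \cite{CE}, every extension of a separable nuclear $C^*$-algebra is semisplit, that is, its quotient map has a completely positive section. Beyond nuclearity, the lifting problem has two parts. One first lifts each finite dimensional operator subsystem, and then passes from these local liftings to a global one.

The first part is governed by tensor products. Effros and Haagerup \cite{EH} showed that an extension is locally split if and only if it remains exact after taking minimal tensor products. Han \cite{H} recast their theorem in terms of operator system quotients. Kirchberg \cite{Ki} showed that all extensions of $\mathcal A$ are locally split if and only if
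$$\mathcal A \otimes_{\min} B(H) = \mathcal A \otimes_{\max} B(H).$$
This is the local lifting property. Zhao, Dong and Tao \cite{ZDT} have recently proved that an exact $C^*$-algebra with this property is nuclear.

This paper concerns the second part. A locally split extension of separable $C^*$-algebras is semisplit when its ideal is nuclear \cite[Section 3]{EH}, but not in general. The algebra constructed in \cite{L}, which has the local lifting property but not the lifting property, gives a counterexample with a non-exact quotient. If $G$ is an exact group and $C^*(G)$ fails the lifting property, as in \cite{ISW,I,R}, then tensoring with the regular representation gives a counterexample with quotient $C^*_r(G)$. The latter method says nothing about free groups, whose full $C^*$-algebras have the lifting property.

We settle the problem for exact $C^*$-algebras. In Section 4, we prove that a separable exact $C^*$-algebra $\mathcal A$ satisfies
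$$\text{every locally split extension of $\mathcal A$ is semisplit} \quad \Longleftrightarrow \quad \text{$\mathcal A$ is nuclear}.$$
Together with \cite{ZDT}, this shows that each of the two parts of the lifting problem, taken alone, characterizes nuclearity among exact $C^*$-algebras.

For local liftings, complete contractivity is as good as complete positivity \cite{EH}. In the final section, we show that this is false for global liftings. Every separable non-nuclear $C^*$-algebra with the completely contractive approximation property has an extension which admits a completely contractive section and is not semisplit.

The obstruction is built in Section 3. We cover a large set of words of length about $8k$ in the free group $\mathbb F_3$ by translates of free sets. We then construct a quotient $H_k$ in which the corresponding subgroups are finite, while the natural map from $C^*_r(\mathbb F_3)$ to $C^*_r(H_k)$ is almost completely contractive on short words. The construction is in the spirit of Gromov's graphical presentations \cite{G,O}, but it uses only the folded graphs of Stallings \cite{S}.

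To carry this obstruction to an arbitrary non-nuclear $C^*$-algebra, we label the edges of a tree by randomly chosen unitaries. This step is motivated by the theorem of Gaboriau and Lyons \cite{GL} and by \cite[Lemma 2.4]{ZDT}. From the latter we take the idea of deducing normality from square summable coefficients by means of the norm $\|\sum y_i \otimes \overline{y_i}\|_{\min}$.

\section{Preliminaries}

All $C^*$-algebras other than ideals are unital, and we abbreviate unital completely positive by ucp. The symbol $\odot$ denotes the algebraic tensor product. A ucp map $\varphi : \mathcal A \to \mathcal B / \mathcal I$ is {\em locally liftable} if its restriction to each finite dimensional operator subsystem has a ucp lifting into $\mathcal B$. An extension $0 \to \mathcal I \to \mathcal B \to \mathcal A \to 0$ of $\mathcal A$ is {\em locally split} if ${\rm id}_{\mathcal A}$ is locally liftable.

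\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] Suppose that a ucp map from a separable operator system into $\mathcal B / \mathcal I$ is a point-norm limit of maps having completely positive liftings. Then it has a ucp lifting.
\item[(ii)] If $\psi$ is a unital self-adjoint map from a finite dimensional operator system $E$ into a $C^*$-algebra, then there is a ucp map $\psi'$ with $\|\psi-\psi'\|_{cb} \le 2 (\dim E) (\|\psi\|_{cb}-1)$.
\item[(iii)] Suppose that $E_1 \subset E_2 \subset \cdots$ are finite dimensional operator subsystems with dense union in $\mathcal A$. If a ucp map $\varphi : \mathcal A \to \mathcal B / \mathcal I$ has a ucp lifting on each $E_n$, then it is locally liftable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) After conjugation, the approximating maps may be assumed unital. Their liftings may then be chosen unital \cite[Remark 8.3]{KPTT}, and \cite[Theorem 6]{A} applies.

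(ii) This is \cite[Corollary B.11]{BO}.

(iii) Given a finite dimensional operator subsystem $E$, we perturb a self-adjoint basis of $E$ to obtain unital self-adjoint maps $E \to E_n$ converging to the inclusion in the cb-norm. Compose them with the given liftings and apply (ii) and (i).
\end{proof}

We write $\lambda_G$ for the left regular representation of a group $G$. For a finite subset $T \subset G$, we put $\mu_T = |T|^{-1} \sum_{t \in T} t \in \mathbb C[G]$. By Fell's absorption principle, $\pi \otimes \lambda_G$ is a multiple of $\lambda_G$ for every unitary representation $\pi$. Likewise, a covariant representation tensored with $\lambda_G$ extends to the reduced crossed product \cite[Proposition 4.1.7]{BO}. If $T=\{t_0,\dots,t_{\Delta-1}\}$ and the elements $t_i t_0^{-1}$ $(i \ge 1)$ are free, then \cite{AO}
\begin{equation}\label{AO}
\|\lambda_G(\mu_T)\| \le 2/\sqrt{\Delta}.
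\end{equation}

We will also use three standard theorems. First, $\mathcal A$ is nuclear if and only if $\mathcal A^{**}$ is injective. Second, a finite von Neumann algebra is injective if
$$\Big\|\sum_{i=1}^d zv_i \otimes \overline{zv_i}\Big\|_{\min}=d$$
for all unitaries $v_1,\dots,v_d$ and all nonzero central projections $z$ \cite[Lemma 2.2]{Ha2}. Third, an exact $C^*$-algebra $\mathcal C$ is locally reflexive \cite[Chapter 9]{BO}. Hence, for any representation of $\mathcal C$, every ucp map from a finite dimensional operator system into $\mathcal C''$ is a point-weak$^*$ limit of ucp maps into $\mathcal C$.

\section{The quotient groups $H_k$}

Let $\mathbb F$ be the free group on $a,b,c$, and let $S_m$ be the set of reduced words of length $m$ in $a^{\pm1}, b^{\pm1}$. For $k \ge 2$, we put
$$n=6k, \qquad \Delta=|S_k|=4 \cdot 3^{k-1},$$
and choose a prime $p$ with $\Delta \le p \le 2\Delta$. We enumerate $S_k=\{x_0,\dots,x_{\Delta-1}\}$, reading the subscripts modulo $\Delta$.

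Let $W \subset S_n$ contain exactly one word from each pair $\{w,w^{-1}\}$. After discarding fewer than $p^3$ words from $W$, we divide the remaining set $W'$ into blocks of size $p^3$ and identify each block with $(\mathbb Z/p\mathbb Z)^3$. For a block, elements $\alpha,\beta,\beta' \in \mathbb Z/p\mathbb Z$ and an integer $0 \le \gamma < \Delta$, we define $T=\{t_0,\dots,t_{\Delta-1}\} \subset \mathbb F$ by
$$t_i = x_i \, c \, w_i \, c^{-1} x_{i+\gamma}^{-1}, \qquad w_i = (i+\alpha,\ \alpha i+\beta,\ \gamma i+\beta').$$
We call $w_i$ the {\em middle words} of $T$. Let $\mathcal T_k$ be the family of these sets $T$, and let $\Lambda_T$ be the subgroup generated by the elements $t_i t_0^{-1}$.

For fixed $i$, the parameters $(\gamma,\alpha,\beta,\beta')$ correspond bijectively to the pairs $(x_{i+\gamma},w_i)$. Hence $\mathcal T_k$ is a partition of $S_k c W' c^{-1} S_k$, and
\begin{equation}\label{average}
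\frac{1}{|\mathcal T_k|} \sum_{T \in \mathcal T_k} \mu_T = \mu_{S_k} \, c \, \mu_{W'} \, c^{-1} \mu_{S_k}.
\end{equation}
Since $w_i-w_j=(i-j)(1,\alpha,\gamma)$, the middle words of $T$ are distinct, and any two of them determine $T$.

In the regular representation, all the $\mu_T$ will be small by (\ref{AO}). This cannot happen near the trivial representation, and the required nearness does not depend on $k$.

\begin{prop}\label{spectral}
There exists $k_0$ with the following property. Suppose that $k \ge k_0$ and that a unitary representation $\sigma$ of $\mathbb F$ has a unit vector $\xi$ with
$${\rm Re}\, \langle \sigma(s)\xi,\xi\rangle \ge 1-10^{-3} \qquad (s=a,b,c).$$
Then $\|\sigma(\mu_T)\| > 2/\sqrt\Delta$ for some $T \in \mathcal T_k$.
\end{prop}

\begin{proof}
Put $h=\sigma(\mu_{S_1})$. We have $\sigma(\mu_{S_m})=P_m(h)$, where $P_0=1$, $P_1=x$ and $3P_{m+1}=4xP_m-P_{m-1}$. Writing $4x=3z+z^{-1}$, we obtain
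$$P_{m+1}(x)-zP_m(x) = (3z)^{-m} \, \frac{z^{-1}-z}{4}.$$
For $\sqrt3/2 \le x \le 1$, we can take $3^{-1/2} \le z \le 1$, increasing with $x$, and we get $P_m(x) \ge z^m$. For $|x| \le \sqrt3/2$, we have $|z|=3^{-1/2}$, and we get $|P_m(x)| \le (m+1)3^{-m/2}$.

Let $z_0=0.95$ and $x_*=(3z_0+z_0^{-1})/4<0.976$. Denote by $e$ the spectral projection of $h$ for $[x_*,1]$. Since $P_n$ is an even function, we have
$$P_n(h) \ge z_0^n e-(n+1)3^{-n/2}.$$
From $\langle(1-h)\xi,\xi\rangle \le 10^{-3}$, we see that $\|\xi-e\xi\|<0.21$. Also, $\|\sigma(c^{-1})\xi-\xi\|<0.05$. Therefore $\zeta=\sigma(c^{-1})e\xi$ satisfies $\|\zeta\| \le 1$ and $\|e\zeta\| \ge 1/2$.

Choose $\eta$ in the range of $e$ with $P_k(h)\eta=e\xi$, so that $\|\eta\| \le z_0^{-k}$. The real part of $\sigma(\mu_W)$ is $P_n(h)$, and
$$\|\mu_W-\mu_{W'}\|_{\ell_1} \le 2p^3/|W| \le 81 \cdot 3^{-3k}.$$
Evaluating (\ref{average}) at $\eta$, we obtain
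$$z_0^{-2k} \max_{T \in \mathcal T_k} \|\sigma(\mu_T)\| \ \ge\ {\rm Re}\,\langle\sigma(\mu_{W'})\zeta,\zeta\rangle \ \ge\ \frac14 z_0^{6k}-(6k+82)3^{-3k}.$$
Since $z_0^8>3^{-1/2}$ and $2/\sqrt\Delta=\sqrt3 \cdot 3^{-k/2}$, the conclusion holds for all large $k$.
\end{proof}

We consider graphs whose oriented edges are labelled by $a^{\pm1},b^{\pm1},c^{\pm1}$, with reversed edges carrying inverse labels. Such a graph is {\em folded} if the edges leaving any given vertex have distinct labels. In a folded graph, a path is reduced if and only if its label is a reduced word.

For $T \in \mathcal T_k$, we take two copies of the ball of radius $k$ in the Cayley tree of $\langle a,b\rangle$. For each $i$, we join the leaf $x_i$ of the first ball to the leaf $x_{i+\gamma}$ of the second by an {\em arc} labelled $cw_ic^{-1}$. The result is a finite folded graph $\Gamma_T$. Let $o_T$ be the center of the first ball. The words $t_it_0^{-1}$ $(i\ge1)$ are the labels of a free basis of $\pi_1(\Gamma_T,o_T)$. Hence they are free in $\mathbb F$, and (\ref{AO}) applies to $T$. We denote the disjoint union of the graphs $\Gamma_T$ by $\Gamma$ and put $L=3(8k+2)$.

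\begin{lem}\label{piece}
A reduced path of length $L$ in $\Gamma$ traverses two whole arcs and is determined by its label.
\end{lem}

\begin{proof}
An arc has length $6k+2$, and a reduced path stays in a ball for at most $2k$ steps. Hence the path traverses two arcs in succession. These are distinct, because the path enters and leaves a ball at different leaves. The letter $c$ is read exactly on entering an arc, and $c^{-1}$ exactly on leaving one. Thus the label reveals two middle words up to inversion. By the choice of $W$, this determines $T$, the arcs and their directions. Since $\Gamma$ is folded, the rest of the path is determined as well.
\end{proof}

Let $B_R$ denote the ball of radius $R$ in $\mathbb F$.

\begin{thm}\label{quotient}
For each $k \ge 2$, there is a quotient group $H_k$ of $\mathbb F$ such that
\begin{enumerate}
\item[(i)] the image of $\Lambda_T$ in $H_k$ is finite for every $T \in \mathcal T_k$;
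\item[(ii)] for every $R$, the map $\lambda_{\mathbb F}(w) \mapsto \lambda_{H_k}(w)$ on ${\rm span}\, \lambda_{\mathbb F}(B_R)$ has cb-norm at most $1+R|B_R|/(6k)$.
\end{enumerate}
\end{thm}

\begin{proof}
By residual finiteness of free groups, each $\Gamma_T$ has a finite connected covering $\Theta_T \to \Gamma_T$ with girth at least $7L$. For a folded graph $Y$, let $Y \times \Gamma$ be the folded graph whose vertices are pairs of vertices and whose edges are pairs of equally labelled edges. We call its connected components the {\em sheets} of $Y$.

A label preserving map $\Theta_T \to Y$, paired with the covering, gives a map $\Theta_T \to Y \times \Gamma$. At each vertex $(y,v)$ of its image, every edge of $\Gamma$ at $v$ has a lift in the image. Hence the image is a whole sheet, and it remains one in any folded graph containing $Y$. We call such sheets {\em complete}.

\medskip
{\em Step 1.} Starting from a single vertex $Z_0$, we construct finite folded graphs $Z_0 \subset Z_1 \subset \cdots$ such that
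\begin{equation}\label{star}
\text{no incomplete sheet of $Z_m$ contains a reduced path of length $4L$.}
\end{equation}

Suppose that $Z_m$ is given. Attach trees of depth $L$ at all its missing edges. We obtain a folded graph $Z_m^+$ in which the vertices at distance less than $L$ from $Z_m$ have degree six, and those at distance $L$ have degree one.

Let $C$ be an incomplete sheet of $Z_m$, lying over $\Gamma_T$, and let $C^+$ be the sheet of $Z_m^+$ containing it. A reduced path that leaves $Z_m$ in $Z_m^+$ never returns. It follows that $C$ is the part of $C^+$ over $Z_m$, and that $C^+$ is a tree of diameter less than $6L$. Hence $C^+ \to \Gamma_T$ lifts to an embedding $C^+ \subset \Theta_T$. We glue a copy of $\Theta_T$ to $Z_m^+$ along the projection $C^+ \to Z_m^+$, and call its edges outside $C^+$ {\em new}. Doing this for all $C$, we obtain $Z_{m+1}$.

New edges meet $C^+$ only at vertices $(z,v)$ with $z$ at distance $L$ from $Z_m$. The path of length $L$ from $Z_m$ to $z$ lifts to $C^+$, so $z$ determines $v$ by Lemma \ref{piece}, and hence determines $C^+$. Therefore $Z_{m+1}$ is folded, the graph formed by the new edges of each copy embeds in it, and new edges of different copies have no common vertex. By construction, every sheet of $Z_{m+1}$ with a vertex over $Z_m$ is complete. Moreover, the girth of $\Theta_T$ and the diameter of $C^+$ show that
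\begin{equation}\label{long}
\begin{gathered}
\text{a nontrivial reduced path of new edges}\\
\text{with both endpoints in $Z_m^+$ has length greater than $L$.}
\end{gathered}
\end{equation}

To verify (\ref{star}), take a reduced path in an incomplete sheet of $Z_{m+1}$ and project it to $Z_{m+1}$. The projection avoids $Z_m$. It cannot contain $L$ consecutive new edges, since by Lemma \ref{piece} the sheet would then be the complete sheet given by that copy of $\Theta_T$. By (\ref{long}), new edges occur only in an initial and a final segment. The remaining segment lies in an attached tree and has length at most $2L$. The total length is less than $4L$.

\medskip
{\em Step 2.} Every vertex of $Z=\bigcup_m Z_m$ has degree six, so $\mathbb F$ acts on the vertices on the right by following labels. Let $H_k$ be the quotient of $\mathbb F$ by the kernel of this action. For each vertex $z$, the sheet containing $(z,o_T)$ is complete, and it contains $(zw,o_T)$ for all $w \in \Lambda_T$. Thus the orbits of $\Lambda_T$ have uniformly bounded size. A finitely generated group has only finitely many subgroups of each finite index, so (i) follows.

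\medskip
{\em Step 3.} Number the edges spelling each middle word in $\Gamma$ from $1$ to $n$. A new edge, from any stage, inherits the number of the edge below it, if there is one. Let $Z^{(j)}$ be obtained from $Z$ by deleting the new edges numbered $j$.

We claim that $Z^{(j)}$ is a forest. A cycle contained in $Z_{m+1}$ but not in $Z_m$ uses a new edge of that stage. Either it consists of such edges and has length at least $7L$, or it contains a path as in (\ref{long}). In both cases, it traverses a whole arc along new edges by Lemma \ref{piece}. Hence it contains a deleted edge.

\medskip
{\em Step 4.} Define a representation $\pi$ of $\mathbb F$ on $\ell_2(Z)$ by $\pi(w)\delta_z=\delta_{zw^{-1}}$. Put $\pi_j(w)\delta_z=\delta_{zw^{-1}}$ if the reduced path from $z$ labelled $w^{-1}$ lies in $Z^{(j)}$, and $\pi_j(w)\delta_z=0$ otherwise. Each component of $Z^{(j)}$ embeds in the Cayley tree of $\mathbb F$, so $\pi_j$ is a compression of a multiple of the regular representation. Consequently, $\pi'=n^{-1}\sum_{j=1}^n \pi_j$ extends to a ucp map on $C^*_r(\mathbb F)$. Since an edge is deleted for at most one $j$, we have $\|\pi(w)-\pi'(w)\| \le |w|/n$.

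Let $X=\sum_{w \in B_R} X_w \otimes \lambda_{\mathbb F}(w)$ with matrix coefficients $X_w$. Then $\|X_w\| \le \|X\|$. Using Fell's principle for $H_k$ and then for $\mathbb F$, we obtain
$$\begin{aligned}
\Big\|\sum X_w \otimes \lambda_{H_k}(w)\Big\| &= \Big\|\sum X_w \otimes \pi(w) \otimes \lambda_{H_k}(w)\Big\| \\
&\le \Big\|\sum X_w \otimes \pi'(w) \otimes \lambda_{H_k}(w)\Big\| + \frac{R|B_R|}{n}\|X\| \\
&\le \Big(1+\frac{R|B_R|}{n}\Big)\|X\|.
\end{aligned}$$
This proves (ii).
\end{proof}

\section{A converse of the Choi-Effros theorem}

We first connect an arbitrary non-nuclear $C^*$-algebra to the free group.

\begin{lem}\label{unitaries}
Suppose that $\mathcal A$ is not nuclear and $\delta>0$. Then there exist a representation $\pi : \mathcal A \to B(K)$, a unit vector $\xi \in K$, and unitaries $u_1,\dots,u_d \in \mathcal A$ and $y_1,\dots,y_d \in \pi(\mathcal A)'$ such that
$$\|\pi(u_i)y_i\xi-\xi\|<\delta \qquad \text{and} \qquad \Big\|\frac1d \sum_{i=1}^d y_i \otimes \overline{y_i}\Big\|_{\min} \le \frac1{10}.$$
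\end{lem}

\begin{proof}
The bidual $\mathcal A^{**}$ has a non-injective direct summand $M$ which is finite or properly infinite. We claim that $M$ admits a conditional expectation, not necessarily normal, onto a non-injective semifinite von Neumann subalgebra $M_0$. If $M$ is finite, we take $M_0=M$. Otherwise $M \cong M \bar\otimes B(L^2(\mathbb R))$, and we take the crossed product of $M$ by a modular group. It is semifinite, and it is non-injective by Takesaki duality. It is also the fixed point algebra of an action of $\mathbb R$ on $M \bar\otimes B(L^2(\mathbb R))$ \cite[Chapters X, XII]{T}, so an invariant mean provides the expectation.

Some finite corner of $M_0$ is non-injective. By Haagerup's criterion in Section 2, there are a nonzero finite projection $q \in M_0$ and unitaries $v_1,\dots,v_d \in qM_0q$ with $\|d^{-1}\sum v_i \otimes \overline{v_i}\|_{\min}<1$. Replacing them by all their products of a fixed large length, we may assume that this norm is at most $1/10$.

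Composing the expectation with a tracial state on $qM_0q$, we obtain a state on $qMq$ invariant under each ${\rm Ad}\, v_i$. By Day's convexity argument, there are normal states on $qMq$ which are almost invariant in norm. Represent $M$ in standard form with conjugation $J$, and put
$$K=JqJ\,L^2(M), \qquad y_i=Jv_iJ|_K.$$
By the Powers-St\o rmer inequality \cite{Ha1}, the vector $\xi \in K$ in the positive cone representing a sufficiently invariant normal state satisfies $\|(v_i+1-q)y_i\xi-\xi\|<\delta$. Finally, Kaplansky's density theorem allows us to replace $v_i+1-q$ by a unitary $u_i \in \mathcal A$.
\end{proof}

Given $d$, let $\Omega=\{1,\dots,d\}^{\mathbb F \times \{a,b,c\}}$, with the uniform product measure $\nu$ and the shift action of $\mathbb F$. We regard $\omega(g,s)$ as a label on the edge from $g$ to $gs$. Let $\mathcal C=C(\Omega) \rtimes_r \mathbb F$, and let $\mathcal C_0$ be its $*$-subalgebra of finite sums $\sum f_w\lambda_w$. The $C^*$-algebra $\mathcal C$ is exact. The measure $\nu$ defines a faithful trace $\tau$ on it, and we write $\mathcal N$ for the associated von Neumann algebra. Let $e_{s,i} \in C(\Omega)$ be the indicator function of $\{\omega : \omega(1,s)=i\}$.

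\begin{lem}\label{correlation}
Suppose that $\mathcal A$ is not nuclear. Then there exist unitaries $u_1,\dots,u_d \in \mathcal A$, a ucp map $\theta : \mathcal A \to \mathcal N^{\rm op}$ and $\zeta \in \mathcal C_0$ with $\tau(\zeta^*\zeta)=1$ such that
\begin{equation}\label{corr}
{\rm Re} \sum_{i=1}^d \tau\big(\zeta^* e_{s,i}\lambda_s \zeta \, \theta(u_i)\big) > 1-10^{-4} \qquad (s=a,b,c).
\end{equation}
Here the products are taken in $\mathcal N$.
\end{lem}

\begin{proof}
Apply Lemma \ref{unitaries} with $\delta=10^{-4}$. Let $U$ be the shift representation of $\mathbb F$ on $L^2(\Omega,\nu;K)$, and let $\mathcal A$ act pointwise through $\pi$. We regard $\xi$ as a constant function. Define a representation $\rho$ of $\mathcal C_0$ by letting $C(\Omega)$ act by multiplication and setting
$$\rho(\lambda_s)=y_{\omega(1,s)}U_s \qquad (s=a,b,c).$$
It commutes with $\pi(\mathcal A)$, and
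\begin{equation}\label{corr0}
{\rm Re} \sum_{i=1}^d \langle \pi(u_i)\rho(e_{s,i}\lambda_s)\xi,\xi\rangle = \frac1d \, {\rm Re} \sum_{i=1}^d \langle\pi(u_i)y_i\xi,\xi\rangle > 1-10^{-4}.
\end{equation}

For $w \in \mathbb F$, we have $\rho(\lambda_w)=y_w(\omega)U_w$, where $y_w(\omega)$ is a product of factors $y_i^{\pm1}$, one for each edge of the geodesic from $1$ to $w$. These factors are independent. Hence $\kappa_w(\omega)=\langle y_w(\omega)\xi,\xi\rangle$ satisfies
$$\int |\kappa_w|^2 \, d\nu = \int \big\langle (y_w \otimes \overline{y_w})\, \xi \otimes \overline\xi,\ \xi \otimes \overline\xi \big\rangle \, d\nu \le 10^{-|w|}.$$
There are $6 \cdot 5^{m-1}$ words of length $m$, so $\sum_w \|\kappa_w\|_2^2<4$. For $x=\sum f_w\lambda_w \in \mathcal C_0$, it follows that
$$|\langle\rho(x)\xi,\xi\rangle| = \Big|\sum_w \int f_w\kappa_w \, d\nu\Big| \le 2\,\tau(x^*x)^{1/2}.$$
Thus this vector state extends to a normal state on $\mathcal N$, which is given by a unit vector $\zeta \in L^2(\mathcal N)$.

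The assignment $x\zeta \mapsto \rho(x)\xi$ extends to a partial isometry $V$ on $L^2(\mathcal N)$ intertwining the actions of $\mathcal C_0$. For a state $f$ on $\mathcal A$, the formula
$$\theta(x)=V^*\pi(x)V+f(x)(1-V^*V)$$
defines a ucp map from $\mathcal A$ into $\mathcal N'$. We identify $\mathcal N'$ with $\mathcal N^{\rm op}$, acting by right multiplication. Then (\ref{corr0}) becomes
$${\rm Re} \sum_i \langle e_{s,i}\lambda_s \zeta\,\theta(u_i),\zeta\rangle>1-10^{-4}.$$
This persists when $\zeta$ is replaced by a sufficiently close unit vector in $\mathcal C_0$.
\end{proof}

\begin{thm}\label{main}
Suppose that $\mathcal A$ is a separable exact $C^*$-algebra. The following are equivalent:
\begin{enumerate}
\item[(i)] $\mathcal A$ is nuclear;
\item[(ii)] every locally split extension $0 \to \mathcal I \to \mathcal B \to \mathcal A \to 0$ with $\mathcal B$ separable is semisplit;
\item[(iii)] every locally liftable ucp map from $\mathcal A$ into a quotient $C^*$-algebra has a ucp lifting;
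\item[(iv)] for any finite set $F \subset \mathcal A$ and $\varepsilon>0$, there is a finite dimensional operator subsystem $E \supset F$ with the following property: for every ucp map $\psi$ from $E$ into a $C^*$-algebra $\mathcal D$, there is a ucp map $\varphi : \mathcal A \to \mathcal D$ with $\|\varphi(x)-\psi(x)\| \le \varepsilon$ for all $x \in F$.
\end{enumerate}
\end{thm}

\begin{proof}
Throughout the proof, $E_1 \subset E_2 \subset \cdots$ are finite dimensional operator subsystems with dense union in $\mathcal A$.

(i) $\Rightarrow$ (ii). This follows from the Choi-Effros theorem.

(ii) $\Rightarrow$ (iii). Let $\varphi : \mathcal A \to \mathcal Q=\mathcal B/\mathcal I$ be locally liftable. Consider the Hilbert $\mathcal Q$-module
$$(\mathcal A \otimes_\varphi \mathcal Q) \oplus (\ell_2 \otimes \mathcal Q),$$
where $\mathcal A$ acts on the second summand through a unital representation on $\ell_2$. By Kasparov's stabilization theorem \cite{K}, this module is isomorphic to $\ell_2 \otimes \mathcal Q$. We obtain a unital $*$-homomorphism $\rho : \mathcal A \to M(\mathbb K \otimes \mathcal Q)$ and a vector $\xi \in \ell_2 \otimes \mathcal Q$ with $\varphi=\langle\xi,\rho(\cdot)\xi\rangle$.

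We claim that $\rho$ lifts locally through the surjection $M(\mathbb K \otimes \mathcal B) \to M(\mathbb K \otimes \mathcal Q)$. Fix a finite dimensional operator subsystem $E$. For finitely many vectors $\eta_i$ in the algebraic part of the module, the map $x \mapsto [\langle\eta_i,\rho(x)\eta_j\rangle]$ has the form
$$x \mapsto X^*[\varphi(x_l^*xx_m)]_{l,m}X+Y^*\gamma(x)Y.$$
Here $x_l \in \mathcal A$, $X$ and $Y$ are matrices over $\mathcal Q$, and $\gamma$ is a completely positive map into scalar matrices. Such a map has a completely positive lifting on $E$. By Lemma \ref{basic} (i), the compression of $\rho|_E$ to each corner $M_m(\mathcal Q)$ has a ucp lifting $\chi_m$.

Let $\varepsilon>0$. There is an approximate unit, quasicentral for $\rho(E)$, in the convex hull of the units of these corners. As in \cite[Theorem 2]{A}, it yields positive scalar matrices $f_j \in M_{m_j}$ with $\sum f_j^2=1$ and
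$$\Big\|\sum_j f_j\rho(x)f_j-\rho(x)\Big\| \le \varepsilon\|x\| \qquad (x \in E),$$
where the sums converge strictly. The map $\sum f_j\rho(\cdot)f_j$ lifts on $E$ to $\sum f_j\chi_{m_j}(\cdot)f_j$. A second application of Lemma \ref{basic} (i) proves the claim.

The pullback of $M(\mathbb K \otimes \mathcal B)$ along $\rho$ is therefore a locally split extension of $\mathcal A$. By Lemma \ref{basic} (iii), so is its separable subalgebra generated by ucp sections over the $E_n$. The hypothesis gives a completely positive lifting of $\rho$. Compressing it by a lifting of $\xi$, we obtain a completely positive lifting of $\varphi$, which can be made unital by Lemma \ref{basic} (i).

(iii) $\Rightarrow$ (iv). Suppose that (iv) fails for $F$ and $\varepsilon$. We may assume that $F \subset E_1$. For each $n$, take a ucp map $\psi_n : E_n \to \mathcal D_n$ witnessing the failure. These maps define a ucp map
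$$\mathcal A \to \prod \mathcal D_n \Big/ \bigoplus \mathcal D_n,$$
which is locally liftable by Lemma \ref{basic} (iii). A ucp lifting $(\varphi_n)$ would satisfy $\|\varphi_n(x)-\psi_n(x)\| \to 0$ for $x \in F$, contrary to the choice of $\psi_n$.

(iv) $\Rightarrow$ (i). Assume to the contrary that $\mathcal A$ is not nuclear. Take $u_i$, $\theta$ and $\zeta$ from Lemma \ref{correlation}. Let $E$ be given by (iv) for $F=\{u_1,\dots,u_d\}$ and $\varepsilon=10^{-4}/d$. Choose $\eta>0$ with
$$2(\dim E)\big((1+\eta)^2-1\big) \le \varepsilon.$$

Since $\mathcal C^{\rm op}$ is locally reflexive, (\ref{corr}) also holds for some ucp map $E \to \mathcal C^{\rm op}$ in place of $\theta$. After a small perturbation, it holds for a unital self-adjoint map $\psi : E \to \mathcal C_0^{\rm op}$ with $\|\psi\|_{cb} \le 1+\eta$. The elements of $\psi(E)$ are supported in some ball $B_R$. We now fix $k \ge k_0$ with $R|B_R|/(6k) \le \eta$ and put $H=H_k$.

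\medskip
{\em Step 1.} Let $N_m$ be a decreasing sequence of finite index normal subgroups of $\mathbb F$ with trivial intersection. Let $\Omega_m$ be the finite set of $N_m$-fixed points in $\Omega$. The diagonal action on $X_m=\Omega_m \times \mathbb F/N_m$ gives a representation $\kappa_m$ of $\mathcal C_0$ on $\ell_2(X_m)$. Put
$$\mathcal D_m=B(\ell_2(X_m)) \otimes C^*_r(H),$$
with the product $\tau_m$ of the canonical tracial states. Define $*$-homomorphisms
$$r_m : \mathcal C_0 \to \mathcal D_m, \qquad r_m(f\lambda_w)=\kappa_m(f\lambda_w) \otimes \lambda_H(w).$$
The uniform measures on $\Omega_m$ converge to $\nu$, and each $w \ne 1$ eventually has no fixed point in $X_m$. Hence $\tau_m \circ r_m \to \tau$ on $\mathcal C_0$.

By Fell's principle, $f\lambda_w \mapsto \kappa_m(f\lambda_w) \otimes \lambda_{\mathbb F}(w)$ extends to a $*$-homomorphism on $\mathcal C$. Theorem \ref{quotient} (ii) therefore shows that $r_m\psi : E \to \mathcal D_m^{\rm op}$ has cb-norm at most $(1+\eta)^2$. By Lemma \ref{basic} (ii) and the choice of $E$, there are ucp maps $\varphi_m : \mathcal A \to \mathcal D_m^{\rm op}$ with
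\begin{equation}\label{close}
\|\varphi_m(u_i)-r_m\psi(u_i)\| \le 2\varepsilon \qquad (1 \le i \le d).
\end{equation}

\medskip
{\em Step 2.} Since left and right multiplications on $L^2(\mathcal D_m,\tau_m)$ commute, the formula
$$\omega_m(x \otimes y)=\tau_m\big(r_m(\zeta)^* \, y \, r_m(\zeta)\,\varphi_m(x)\big)$$
defines a positive functional on $\mathcal A \otimes_{\max} \mathcal D_m$. Its norm tends to $1$. Let $\mathcal D=\prod \mathcal D_m$ and let $\mathcal U$ be a free ultrafilter. Denote by $\Pi$ the GNS representation of the state $\omega=\lim_{\mathcal U}\omega_m$ on $\mathcal A \otimes_{\max} \mathcal D$. The sequence $r_m(\zeta)$ is bounded, so $\omega(1 \otimes y^*y)=0$ for $y$ in the ideal
$$\mathcal J=\{(y_m) \in \mathcal D : \lim_{\mathcal U}\tau_m(y_m^*y_m)=0\}.$$
It follows that $\Pi$ vanishes on $\mathcal A \odot \mathcal J$. The $*$-homomorphism $r=(r_m) : \mathcal C_0 \to \mathcal D$ is trace preserving modulo $\mathcal J$, so it induces an embedding $\mathcal C \subset \mathcal D/\mathcal J$.

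Let $v$ be the homomorphism from $\mathbb F$ into the unitary group of $\mathcal A \odot \mathcal C_0$ with
$$v(s)=\sum_{i=1}^d u_i \otimes e_{s,i}\lambda_s \qquad (s=a,b,c),$$
and put $\sigma=\Pi \circ ({\rm id} \otimes r) \circ v$. By (\ref{corr}) for $\psi$ and (\ref{close}), the cyclic vector $\xi_\omega$ satisfies
$${\rm Re}\,\langle\sigma(s)\xi_\omega,\xi_\omega\rangle \ge 1-10^{-4}-2d\varepsilon>1-10^{-3}.$$
By Proposition \ref{spectral}, there is $T \in \mathcal T_k$ with
\begin{equation}\label{large}
\|\sigma(\mu_T)\|>2/\sqrt\Delta.
\end{equation}

\medskip
{\em Step 3.} By Theorem \ref{quotient} (i), the subalgebra
$$\mathcal F_m=B(\ell_2(X_m)) \otimes {\rm span}\,\lambda_H(\Lambda_T) \subset \mathcal D_m$$
is finite dimensional. Put $\mathcal F=\prod \mathcal F_m$. For $z=(z_m) \in \mathcal A \odot \mathcal F$, we have
$$\|\Pi(z)\| \le \sup_m\|z_m\|_{\mathcal A \otimes_{\max} \mathcal D_m} \le \sup_m\|z_m\|_{\mathcal A \otimes \mathcal F_m} \le \|z\|_{\min}.$$
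Thus $\Pi$ restricts to a representation of $\mathcal A \otimes_{\min} \mathcal F$ which vanishes on $\mathcal A \odot (\mathcal F \cap \mathcal J)$. Since $\mathcal A$ is exact, this representation factors through
$$\mathcal A \otimes_{\min} \big(\mathcal F/(\mathcal F \cap \mathcal J)\big) \ \subset\ \mathcal A \otimes_{\min} (\mathcal D/\mathcal J).$$

We have $v(w) \in \mathcal A \odot C(\Omega)\lambda_w$ for every $w$, and $\mu_Tt_0^{-1}$ is supported on $\Lambda_T$. Hence $({\rm id} \otimes r)(v(\mu_Tt_0^{-1}))$ belongs to $\mathcal A \odot \mathcal F$, and
$$\|\sigma(\mu_T)\|=\|\sigma(\mu_Tt_0^{-1})\| \le \|v(\mu_T)\|_{\mathcal A \otimes_{\min} \mathcal C}.$$
The embedding $f\lambda_w \mapsto f\lambda_w \otimes \lambda_{\mathbb F}(w)$ of $\mathcal C$ into $\mathcal C \otimes_{\min} C^*_r(\mathbb F)$ carries $v$ to $v \otimes \lambda_{\mathbb F}$. By Fell's principle and (\ref{AO}), the last norm equals $\|\lambda_{\mathbb F}(\mu_T)\| \le 2/\sqrt\Delta$. This contradicts (\ref{large}).
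\end{proof}

\begin{rem}
Exactness cannot be omitted, since $C^*(\mathbb F)$ has the lifting property. The theorem also has no direct analogue for operator systems. Every operator subsystem of a matrix algebra is exact and trivially satisfies (iii), but need not be nuclear. We do not know whether (ii) implies the lifting property for every separable $C^*$-algebra.
\end{rem}

\section{Completely bounded sections}

A $C^*$-algebra has the {\em completely bounded approximation property} with constant $C$ if its identity map is a point-norm limit of finite rank maps of cb-norm at most $C$. When $C=1$, this is the completely contractive approximation property. Such algebras are exact \cite[Chapter 12]{BO}.

\begin{cor}\label{cb}
Suppose that $\mathcal A$ is separable and has the completely bounded approximation property with constant $C$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\mathcal A$ is nuclear;
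\item[(ii)] every separable extension of $\mathcal A$ having a linear section of cb-norm at most $C$ is semisplit.
\end{enumerate}
\end{cor}

\begin{proof}
In view of the Choi-Effros theorem and Theorem \ref{main}, it suffices to show that a locally split extension $q : \mathcal B \to \mathcal A$ has a section of cb-norm at most $C$. We use Arveson's patching argument \cite{A}.

Let $(x_j)$ be a dense sequence in $\mathcal A$. Composing finite rank approximations of the identity with local liftings, we obtain maps $\psi_m : \mathcal A \to \mathcal B$ with $\|\psi_m\|_{cb} \le C$ and $\|q\psi_m(x_j)-x_j\|<2^{-m}$ for $j \le m$. Put $s_1=\psi_1$ and
$$s_{m+1}=e_m^{1/2}s_m(\cdot)e_m^{1/2}+(1-e_m)^{1/2}\psi_{m+1}(\cdot)(1-e_m)^{1/2},$$
where $e_m$ belongs to a quasicentral approximate unit of $\ker q$. Then $\|s_m\|_{cb} \le C$ and $qs_m=q\psi_m$. If $e_m$ is taken sufficiently far along, then $\|s_{m+1}(x_j)-s_m(x_j)\|<2^{1-m}$ for $j \le m$. The point-norm limit of $(s_m)$ is the required section.
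\end{proof}

\begin{cor}
\begin{enumerate}
\item[(i)] A countable exact group $G$ is amenable if and only if every locally split extension of $C^*_r(G)$ is semisplit.
\item[(ii)] For $2 \le m \le \infty$, there is a separable extension of $C^*_r(\mathbb F_m)$ which has a completely contractive section but no completely positive section.
\end{enumerate}
\end{cor}

\begin{proof}
The algebra $C^*_r(G)$ is nuclear if and only if $G$ is amenable, and $C^*_r(\mathbb F_m)$ has the completely contractive approximation property \cite{DH}.
\end{proof}

Since unital complete contractions are completely positive, the completely contractive section in (ii) cannot be chosen unital.

\end{document}
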